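\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\HH{\mathbb H}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\cH{\mathcal H}
\def\g{\mathfrak g}
\def\m{\mathfrak m}
\def\del{\partial}
\def\inv{^{-1}}
\def\pisharp{\Pi^\sharp}
\newcommand{\llog}[1]{\langle\log {#1}\rangle}
\newcommand{\mlog}[1]{\langle-\log {#1}\rangle}
\newcommand{\red}{{\mathrm{red}}}
\newcommand{\reg}{{\mathrm{reg}}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

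\begin{document}
\title[Resolution of generically symplectic Poisson manifolds]
{A resolution theorem\\ for generically symplectic Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact or algebraic complex manifold with a generically
symplectic Poisson structure $\Pi$. Assume that the degeneracy divisor
$D(\Pi)$ has normal crossings outside a subset of codimension 3. We prove
that $D(\Pi)$ is log canonical everywhere, and that $(X,\Pi)$ has a
projective Poisson modification which is a log-symplectic orbifold with
normal-crossing degeneracy divisor. The hypothesis is necessary, and orbifold
points cannot in general be avoided. We also prove that a compact K\"ahlerian
Poisson manifold of dimension 4 or more which has a single sufficiently general
normal-crossing point of maximal multiplicity is toric.
\end{abstract}
\maketitle

Let $(X,\Pi)$ be a connected holomorphic Poisson manifold of dimension $2n$. It is
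\emph{generically symplectic} if $\Pi^n\neq0$. The zeros of $\Pi^n$ then form an
anticanonical divisor $D=D(\Pi)$, and $\Phi=\Pi\inv$ is a symplectic form on
$U=X\setminus D$. As in Ran's paper \cite{ran}, we reserve the term
\emph{log-symplectic} for the case where $D$ is reduced with local normal crossings.
In that case $\Phi$ identifies log vector fields with log forms, and so brings
the Hodge theory of $U$ to bear on $\Pi$. This is the basis of the
unobstructedness theorem of \cite{ran}, of the local Torelli theorem of
Matviichuk, Pym and Schedler \cite{mps}, and of Harder's work \cite{harder} on
the cohomology of $U$.

Many basic examples, such as Hilbert schemes of Poisson surfaces and the
Feigin-Odesskii structures on projective space, have worse singularities.
One would therefore like to know which structures can be made log-symplectic by
a modification of $X$. Hironaka's theorem does not answer this: as is pointed
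out in the introduction of \cite{mps}, a resolution of $D$ usually makes $\Phi$
degenerate, so that $\Pi$ acquires poles. Resolutions are known in special cases,
notably for Hilbert schemes of a surface with a smooth anticanonical curve
\cite{ran-hilb}. Recently Lapointe, Matviichuk, Pym and Zupancic \cite{lmpz}
have used weighted blowups to desingularize Poisson subvarieties of threefolds,
and have found singularities which cannot be blown up at all.

Our main result (Theorem \ref{mainthm}) answers the question in every
dimension. It says that $(X,\Pi)$ is resolved by a log-symplectic
\emph{orifold}, with abelian isotropy groups, if and only if $D$ has normal
crossings outside a subset of codimension 3 in $X$. Thus it is enough that $D$
be reduced and have only nodes in codimension 2. Nothing is required of the deeper
singularities, because the Jacobi identity controls them. In particular they are
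automatically log canonical. For an arbitrary generically symplectic structure
we obtain a purity statement: every component of the locus where $(X,D)$ is not
log canonical has codimension at most 2 (Corollary \ref{purity}). Example
\ref{elliptic} shows that a resolution by a manifold need not exist.

Our second result concerns general position. The hypothesis in \cite{ran} is a
genericity condition on the matrix of $\Pi$ along $D$, and the examples given
there are toric. Lima and Pereira \cite{lima-pereira} proved that in dimension
4 or more, a log-symplectic Fano manifold with cyclic Picard group and simple
normal-crossing divisor is a toric $\P^{2n}$. We show (Theorem \ref{toric}) that
if $X$ is compact K\"ahlerian, $2n\geq4$, and $D$ has \emph{one} normal-crossing
point of multiplicity $2n$ at which the coefficients of $\Phi$ are linearly
independent over $\Q$, then $(X,\Pi)$ is toric. No assumption is made on the
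Picard group, on the positivity of $-K_X$, or on $D$ away from that point.

The proof of the main theorem has two steps. In \S\ref{ext-sec} we show that a
\emph{closed} 2-form which is logarithmic outside codimension 3 is logarithmic on
a resolution. Applied to $\Phi$, this shows that $(X,D)$ is log canonical.
The minimal model program then supplies a modification on which $\Phi$ stays
nondegenerate, but whose singularities are a priori only dlt. In
\S\ref{local-sec} we integrate the residues of $\Phi$ along a stratum of this
model and obtain an Euler vector field transverse to the stratum. It splits a
finite cover of the model formally as a product. A singularity of the stratum
would therefore spread into $U$, which is smooth.

The first step is a version, for pairs, of the extension theorems of van
Straten-Steenbrink \cite{svs} and Flenner \cite{flenner}. Like theirs it rests on
Steenbrink's vanishing theorem, and we use duality as Kebekus and Schnell
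\cite{ks} do. The extension theorem of \cite{gkkp} does not apply here, since it
assumes log canonicity. The second step is in the spirit of Kaledin's product
decomposition of symplectic singularities \cite{kaledin} and Namikawa's
equisingularity theorem \cite{namikawa}. On a manifold with normal-crossing divisor, a
corresponding normal form is in \cite{mps}.

We use the complex topology throughout. If $X$ and $\Pi$ are algebraic, so are all
the modifications of $X$ that we construct.

\section{Basics}
\subsection{Log forms, nodal structures}\label{log-sec}
Let $(X,\Pi)$ be generically symplectic. Hamiltonian flows preserve $D_\red$.
Hence $\Pi$ is a section of $\wedge^2T_X\mlog{D_\red}$ wherever $D_\red$ has normal
crossings. If moreover $D$ is reduced there, then $\Pi^n$ generates
$\det T_X\mlog{D}$, and we have mutually inverse isomorphisms
\[\pisharp:\Omega^1_X\llog{D}\to T_X\mlog{D},\qquad v\mapsto i_v\Phi\]
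(cf. \cite{ran}, Lemma 1). Thus at such points $\Phi$ is a closed nondegenerate
log form.

We call $\Pi$ \emph{nodal} if $D$ is reduced with local normal crossings outside
a closed analytic subset of codimension $\geq3$ in $X$.

\begin{defn}
A \emph{log-symplectic orbifold} is a normal complex space, with a reduced divisor
and a meromorphic 2-form, which is locally of the form
\[(\C^{2n},\ \{y_1\cdots y_k=0\},\ \Phi')/\Gamma .\]
Here $\Gamma$ is a finite group of diagonal matrices acting freely in codimension 1,
and $\Phi'$ is a germ of a $\Gamma$-invariant closed nondegenerate log 2-form.

A \emph{log-symplectic resolution} of $(X,\Pi)$ is a projective bimeromorphic morphism
$f:\tilde X\to X$, isomorphic over $U$, such that
$(\tilde X,f\inv(D)_\red,f^*\Phi)$ is a log-symplectic orbifold.
\end{defn}
The inverse of $f^*\Phi$ is then a holomorphic Poisson structure on $\tilde X$, and
$f$ is a Poisson map.

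\subsection{Log resolutions}
A \emph{log resolution} of a divisor $D$ on a $d$-dimensional manifold $X$ will mean
a projective bimeromorphic morphism $g:Y\to X$, isomorphic over $X\setminus D$, such that
$Y$ is smooth and $E=g\inv(D)_\red$ has simple normal crossings (snc).
Steenbrink's vanishing theorem (\cite{steenbrink}, Thm. 2(b)) states that
\begin{equation}\label{vanishing}
R^qg_*\big(\Omega^p_Y\llog{E}(-E)\big)=0,\qquad p+q>d.
\end{equation}
In the analytic case this follows from Saito's theorem on projective direct images
(\cite{saito}, Thm. 2.14): up to shift, the direct images in question are the graded
pieces of the de Rham complex of the Hodge module $j_!\Q[d]$, where $j$ is the inclusion
of $X\setminus D$.

\subsection{Singularities of pairs}\label{mmp-sec}
See \cite{km}, \cite{kollar} for the terms klt, lc (log canonical) and lc center,
and \cite{fujino} for the analytic setting. A pair $(V,\Delta)$ with $\Delta$ reduced
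is \emph{dlt} if it is lc, and is smooth with snc boundary at a general point of each
lc center. We use the following facts.

(A) If $(V,\Delta)$ is dlt, then $V$ has rational singularities, so is Cohen-Macaulay.
A nonempty intersection of $k$ components of $\Delta$, with its reduced structure, has
pure codimension $k$ and is normal with rational singularities. Its components are lc
centers. (\cite{km}, 5.22; \cite{kollar}, 4.16, 4.19.)

(B) Under a finite cover which is \'etale in codimension 1, an lc pair pulls back to an lc
pair, and lc centers map onto lc centers. (\cite{km}, 5.20 and its proof.)

(C) Let $(Y,\Theta)$ be a klt pair with rational coefficients and $g:Y\to X$ projective
and bimeromorphic. Then $\bigoplus_m g_*\O_Y(\lfloor m(K_Y+\Theta)\rfloor)$ is locally
finitely generated (\cite{bchm}, Thm. 1.2; \cite{fujino}, Thm. 1.18). Its $\Proj$ is the
lc model $X'$. It is normal, the map $\phi:Y\dashrightarrow X'$ extracts no divisor, and
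$\phi_*(K_Y+\Theta)$ is ample over $X$. Also, a klt pair has locally a small projective
$\Q$-factorialization (\cite{bchm}, Cor. 1.4.3; \cite{fujino}, Thm. 1.24).

(D) If $Z$ has rational singularities, every holomorphic form on $Z_\reg$ extends
holomorphically to a resolution. (\cite{ks}, Cor. 1.8.)

\begin{lem}\label{primitive}
Let $(Z,x)$ be a germ with rational singularities and $\alpha$ a closed holomorphic
1-form on $Z_\reg$. Then $\alpha=dh$ for some $h\in\O_{Z,x}$.
\end{lem}
\begin{proof}
Let $r$ be a resolution of $Z$. As $Z$ is normal, the exponential sequence embeds
$R^1r_*\Z$ in $R^1r_*\O=0$. Hence $H^1(r\inv(x),\C)=0$. By (D), $r^*\alpha$ is a closed
holomorphic form, so it has a holomorphic primitive near $r\inv(x)$. The primitive
descends to $Z$ by normality.
\end{proof}

The next lemma is a form of Hacon's dlt blowup (\cite{kollar}, 1.34; \cite{fujino},
Thm. 1.21). We give the argument in order to include compact analytic $X$.
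\begin{lem}\label{dlt}
Let $D$ be a reduced divisor on a compact or algebraic manifold $X$, with $(X,D)$ lc.
Then there is a projective bimeromorphic morphism $f:\tilde X\to X$, isomorphic over
$X\setminus\sing(D)$, such that, with $\tilde D=f\inv(D)_\red$,\par
(i) $K_{\tilde X}+\tilde D=f^*(K_X+D)$;\par
(ii) $(\tilde X,\tilde D)$ is dlt;\par
(iii) every component of $\tilde D$ is $\Q$-Cartier.
\end{lem}
\begin{proof}
Take a log resolution $g:Y\to X$ composed of blowups with centers over $\sing(D)$, and an
effective exceptional divisor $G$ with $-G$ ample over $X$. As $(X,D)$ is lc,
\[K_Y+E=g^*(K_X+D)+F\]
with $F$ effective and exceptional. For small rational $\epsilon,\delta>0$ the boundary
$\Theta=E-\epsilon G-\delta g^*D$ is klt, and $F-\epsilon G$ has positive coefficient along
each component of $F$. Modulo pullbacks from $X$ we have $K_Y+\Theta=F-\epsilon G$.

Let $\phi:Y\dashrightarrow\tilde X$ be the lc model over $X$. The divisor
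$\phi_*(F-\epsilon G)$ is exceptional and ample over $X$, so its coefficients are $\leq0$ by
the negativity lemma. Thus $\phi$ contracts $F$, which gives (i). Since $-G$ is relatively
ample, $\phi$ is an open embedding on $Y\setminus F$. The lc centers of $(Y,E-F)$ are strata
of $E$ not contained in $F$. This gives (ii).

Let $P$ be a component of $\tilde D$. The pair $(\tilde X,\tilde D-\delta f^*D)$ is klt, being
crepant to $(X,(1-\delta)D)$. Apply (C), on a local small $\Q$-factorialization, to the
boundary $\tilde D-\delta f^*D-\epsilon' P$ with $\epsilon'>0$ small. We find that
$\bigoplus_m\O_{\tilde X}(-mP)$ is locally finitely generated. Its $\Proj$ is a small modification
of $\tilde X$, isomorphic over $\tilde X_\reg$, on which $P$ becomes $\Q$-Cartier. Such a modification
preserves (i) and (ii), and components which were $\Q$-Cartier remain so. Treating the
components in turn, we get (iii).
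\end{proof}

\section{Extension of closed log forms}\label{ext-sec}
In this section $D$ is any divisor on a $d$-dimensional manifold $X$, $g:Y\to X$ is a log
resolution, and $S\subset D$ is a closed analytic subset of codimension $\geq c$ in $X$.
We write $\cH^i_S$ for local cohomology sheaves.

\subsection{A depth estimate}
\begin{lem}\label{depth}
$\cH^b_S\big(Rg_*\Omega^a_Y\llog{E}\big)=0$ for $a+b<c$.
\end{lem}
\begin{proof}
Put $M=Rg_*\big(\Omega^{d-a}_Y\llog{E}(-E)\big)$. By \eqref{vanishing}, $M$ has no cohomology in
degrees $>a$. As $X$ is smooth, $M$ is locally represented by a bounded complex of free
$\O_X$-modules of finite rank in degrees $\leq a$. The wedge product pairs
$\Omega^a_Y\llog{E}$ perfectly with $\Omega^{d-a}_Y\llog{E}(-E)$ into $\Omega^d_Y$. So duality
for $g$ gives
\[Rg_*\Omega^a_Y\llog{E}\simeq R\cH om(M,\Omega^d_X).\]
The right side is locally a bounded complex of free modules in degrees $\geq-a$. The lemma
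follows because $\cH^i_S(\O_X)=0$ for $i<c$.
\end{proof}

\subsection{Comparison with the complement}
Closedness gains one in codimension over what Lemma \ref{depth} gives directly. We
need exactly this gain.
\begin{prop}\label{extension}
Let $\psi$ be a closed holomorphic $p$-form on $X\setminus D$ such that $g^*\psi$ is a
section of $\Omega^p_Y\llog{E}$ over $Y\setminus g\inv(S)$. If $c\geq p+1$, then $g^*\psi$ is
a section of $\Omega^p_Y\llog{E}$ over all of $Y$.
\end{prop}
\begin{proof}
The subcomplex of forms of degree $\geq p$ in the log complex gives an exact triangle
\[\mathcal A=Rg_*\Omega_Y^{\geq p}\llog{E}\ \to\ \mathcal B=Rg_*\Omega_Y^\bullet\llog{E}
\ \to\ \mathcal Q=Rg_*\Omega_Y^{<p}\llog{E}.\]
The log complex computes the cohomology of the complement \cite{deligne}, so
$\mathcal B\simeq Rj_*\C_{X\setminus D}$. Since $S$ is disjoint from $X\setminus D$, we have
$\cH^i_S(\mathcal B)=0$ for all $i$. The complex $\mathcal Q$ is a successive extension of the
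complexes $Rg_*\Omega^a_Y\llog{E}[-a]$, so $\cH^i_S(\mathcal Q)=0$ for $i<c$ by Lemma
\ref{depth}. Therefore
\[\cH^i_S(\mathcal A)=0,\qquad i\leq c.\]
In particular $\HH^{p+1}_S(X,\mathcal A)=0$, and the restriction
$\HH^p(X,\mathcal A)\to\HH^p(X\setminus S,\mathcal A)$ is onto. But for any open $W\subset X$,
$\HH^p(W,\mathcal A)$ is the space of closed log $p$-forms on $g\inv(W)$.
\end{proof}

\section{Local structure of dlt models}\label{local-sec}
In this section $(V,\Delta)$ is a germ at $x$ of a dlt pair of dimension $2n$, and
$\Delta_1,\dots,\Delta_k$ are the components of $\Delta$. We assume given a closed meromorphic
2-form $\Phi$ which is a nondegenerate log form outside a subset of codimension $\geq2$.
By Hartogs' theorem it is then a nondegenerate log form at every point where $V$ is
smooth and $\Delta$ is snc. On this open set we denote the inverse of $v\mapsto i_v\Phi$ by
$\pisharp$.

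\subsection{The Cartier case}
Suppose that $\Delta_i=\ddiv(y_i)$ for all $i$, and put
\[R=\O_{V,x},\qquad I=(y_1,\dots,y_k),\qquad \eta_i=dy_i/y_i.\]
Let $Z$ be the subspace defined by $I$. By (A), $V$ is Cohen-Macaulay and $Z$ has codimension
$k$, so the $y_i$ form a regular sequence. Thus $Z$ is Cohen-Macaulay. It is generically
reduced by the dlt condition, hence reduced. By (A) again it is normal with rational
singularities. At each point of $Z_\reg$, $V$ is smooth and the $y_i$ are part of a
coordinate system.

\begin{lem}\label{euler}
There is a derivation $\xi$ of $R$ such that
\[\xi(R)\subset I,\qquad \xi(y_i)\in(1+I)\,y_i\quad(i=1,\dots,k).\]
\end{lem}
\begin{proof}
Along $Z_\reg$ the exterior derivative preserves $I\cdot\Omega^\bullet_V\llog{\Delta}$, and the
quotient is the differential graded algebra
\begin{equation}\label{dga}
\Omega^\bullet_V\llog{\Delta}\otimes\O_{Z_\reg}
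=\wedge^\bullet(\C\eta_1\oplus\dots\oplus\C\eta_k)\otimes\Omega^\bullet_{Z_\reg}.
\end{equation}
Write the image of $\Phi$ in it as
\[\sum_{i<j}b_{ij}\,\eta_i\wedge\eta_j+\sum_i\eta_i\wedge\alpha_i+\Phi_0,\qquad b_{ji}=-b_{ij},\]
where $b_{ij},\alpha_i,\Phi_0$ are holomorphic forms on $Z_\reg$ of degrees $0,1,2$. Since
$d\Phi=0$ and $Z_\reg$ is connected, the $b_{ij}$ are constant and the $\alpha_i$ are closed.
By Lemma \ref{primitive} there is $h\in R$ with $d(h|_Z)=\sum_i\alpha_i$. Set
\[\theta=\sum_{i,j}b_{ij}\eta_j+dh,\qquad \xi=\pisharp(\theta).\]
This is a log vector field outside codimension 2. As $V$ is normal, the functions $\xi(a)$,
$a\in R$, and $\xi(y_i)/y_i$ are holomorphic.

Let $e$ be the section of $T_V\mlog{\Delta}\otimes\O_{Z_\reg}$ which kills $\Omega^1_{Z_\reg}$ and
takes the value 1 on each $\eta_i$. In local coordinates it is $\sum y_i\del/\del y_i$. By
construction $\theta$ has image $i_e\Phi$ in \eqref{dga}. So $\xi$ restricts to $e$. This means
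that $\xi(a)$ and $\xi(y_i)/y_i-1$ vanish on $Z_\reg$. Since $Z$ is reduced, they lie in $I$.
\end{proof}

\begin{lem}\label{product}
The $I$-adic completion of $R$ is
\[\hat R\simeq\O_{Z,x}[[w_1,\dots,w_k]],\]
where each $w_i$ is a unit multiple of $y_i$. If $V\setminus\Delta$ is smooth, then $Z$ and $V$
are smooth and $\Delta$ is snc.
\end{lem}
\begin{proof}
By Lemma \ref{euler}, $\xi$ preserves $I^j$ and acts on $I^j/I^{j+1}$ as multiplication by $j$.
Hence $\prod_{j=0}^{m-1}(\xi-j)$ kills $R/I^m$. So $R/I^m$ is the direct sum of the eigenspaces
of $\xi$, the projections onto them are polynomials in $\xi$, and the $j$-eigenspace maps
isomorphically to $I^j/I^{j+1}$. These decompositions are compatible as $m$ varies. They are
multiplicative because $\xi$ is a derivation. As the $y_i$ form a regular sequence, we get
ring isomorphisms
\[\hat R\simeq\prod_{j\geq0}I^j/I^{j+1}=\O_{Z,x}[[w_1,\dots,w_k]],\]
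where $w_i$ is the component of $y_i$ of eigenvalue 1. The ideal $y_i\hat R$ is closed and
$\xi$-stable, so $w_i=u_iy_i$ for some $u_i\in\hat R$. Since $w_i\equiv y_i$ modulo $I^2$ and
the $y_i$ are a basis of $I/I^2$, we have $u_i\equiv1$ modulo $I$. So $u_i$ is a unit.

Now assume $V\setminus\Delta$ smooth, and put $y=y_1\cdots y_k$. Then $R[1/y]$ is regular, and
so is $\hat R[1/y]$ because $R$ is excellent. Let $\m$ be the maximal ideal of $\O_{Z,x}$.
The ideal $\mathfrak p=\m\hat R$ has quotient $\C[[w_1,\dots,w_k]]$, so it is a prime not
containing $y$. Thus $\O_{Z,x}\to\hat R_{\mathfrak p}$ is a flat local homomorphism to a regular
local ring. It follows that $\O_{Z,x}$ is regular, i.e. $x\in Z_\reg$.
\end{proof}

\subsection{The $\Q$-Cartier case}
\begin{prop}\label{orbifold}
Assume that the $\Delta_i$ are $\Q$-Cartier and $V\setminus\Delta$ is smooth. Then
$(V,\Delta,\Phi)$ is a log-symplectic orbifold.
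\end{prop}
\begin{proof}
Choose $r>0$ and functions $s_i$ with $\ddiv(s_i)=r\Delta_i$. Normalize the cover of $V$ given by
$y_i^r=s_i$, $i=1,\dots,k$, and let $V'$ be its germ at a point over $x$. Then $V=V'/\Gamma$ for a
subgroup $\Gamma\subset\mu_r^k$. The cover is \'etale over $V_\reg$, where each $s_i$ is locally an
$r$-th power. So the pullback $\Delta'_i=\ddiv(y_i)$ of $\Delta_i$ is reduced, and the complement of
$\Delta'=\sum\Delta'_i$ is smooth.

By (B), $(V',\Delta')$ is lc, and a general point of any of its lc centers lies over the snc
locus of $(V,\Delta)$. So $(V',\Delta')$ is dlt. Each $\Delta'_i$ is irreducible: by (A), two of
its components would meet along an lc center, and $\Delta'_i$ is smooth at a general point of
such a center.

Lemma \ref{product} therefore applies to $(V',\Delta')$ and the pullback of $\Phi$. It shows that
$V'$ is smooth and the $y_i$ are part of a coordinate system. They are eigenfunctions for the
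abelian group $\Gamma$, so they can be completed to a coordinate system of eigenfunctions.
The pullback of $\Phi$ is a nondegenerate log form on all of $V'$ by Hartogs' theorem.
\end{proof}

\section{Main theorem}
\subsection{Main result}
\begin{thm}\label{mainthm}
Let $(X,\Pi)$ be a generically symplectic Poisson manifold, compact or algebraic, with
degeneracy divisor $D$. The following are equivalent:\par
(i) $\Pi$ is nodal, i.e. $D$ is reduced with normal crossings outside codimension 3;\par
(ii) $\Phi=\Pi\inv$ pulls back to a log form on every log resolution of $D$;\par
(iii) $(X,D)$ is log canonical;\par
(iv) $(X,\Pi)$ has a log-symplectic resolution.\par
The resolution in (iv) may be taken to be an isomorphism over $X\setminus\sing(D)$.
\end{thm}
\begin{proof}
We use $\Phi^n$ to define the canonical divisor of each model of $X$. Thus $K_X+D=0$.

(i)$\Rightarrow$(ii). Let $S\subset D$ be a closed analytic subset of codimension $\geq3$ outside
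which $D$ is reduced with normal crossings. By \S\ref{log-sec}, $\Phi$ is a log form on
$X\setminus S$. So its pullback to a log resolution is a log form over $X\setminus S$. Now apply
Proposition \ref{extension} with $p=2$, $c=3$.

(ii)$\Rightarrow$(iii). On a log resolution, $g^*\Phi^n$ is a log form. So
$K_Y+E\geq0=g^*(K_X+D)$. This says that $D$ is reduced and $(X,D)$ is lc.

(iii)$\Rightarrow$(i). An lc divisor is reduced. Let $W$ be a component of $\sing(D)$ of
codimension 2 in $X$. Blowing up $W$ shows that $D$ has multiplicity 2 at a general point of $W$.
Near such a point $D$ therefore has an equation $y_2^2=y_1^m$ with $m\geq2$. Its lc threshold is
$\frac12+\frac1m$, so $m=2$. Thus the points of $W$ at which the Hessian of a local equation
has rank $<2$ form a proper analytic subset. Away from this subset and from the singular
locus of $\sing(D)$, the Morse lemma with parameters shows that $D$ has normal crossings along $W$.

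(ii) and (iii)$\Rightarrow$(iv). Take $f:\tilde X\to X$ as in Lemma \ref{dlt}. Every component
of $\tilde D$ appears on some log resolution. So by (ii), $f^*\Phi$ is a log form outside
codimension 2. It is nondegenerate there because
\[\ddiv(f^*\Phi^n)+\tilde D=K_{\tilde X}+\tilde D=f^*(K_X+D)=0.\]
Also $\tilde X\setminus\tilde D=U$ is smooth. Hence Proposition \ref{orbifold} applies at every
point of $\tilde X$.

(iv)$\Rightarrow$(iii). Let $f$ be a log-symplectic resolution and $\tilde D=f\inv(D)_\red$.
Then $K_{\tilde X}+\tilde D=0=f^*(K_X+D)$. The pair $(\tilde X,\tilde D)$ is lc, being locally a
quotient of an snc pair by a finite group acting freely in codimension 1. So $(X,D)$ is lc.
\end{proof}

\begin{rem}\label{local-rem}
Compactness was used only to have finitely many blowups and components, and uniform degrees of
generation in (C). So the theorem holds, with the same proof, after shrinking an
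arbitrary complex manifold around a compact subset. In particular it holds for germs.
\end{rem}

\begin{cor}\label{purity}
For any generically symplectic Poisson manifold, the locus where $(X,D)$ is not log canonical
is the union of the multiple components of $D$ and of those codimension-2 components of
$\sing(D_\red)$ along which $D_\red$ is not generically nodal.
\end{cor}
\begin{proof}
Apply the equivalence of (i) and (iii) to the germ of $X$ at each point.
\end{proof}

\begin{cor}
If $\Pi$ is nodal and has corank $2m$ at $x$, then
\[m\leq\mult_x(D)\leq2m.\]
In particular, a nodal structure vanishes nowhere to order 3.
\end{cor}
\begin{proof}
By Weinstein's splitting theorem we may assume that $\dim(X)=2m$ and $\Pi(x)=0$. If $\Pi$ vanishes
to order $s\geq 1$, then $\mult_x(D)\geq sm$. Since $(X,D)$ is lc, blowing up $x$ gives
$\mult_x(D)\leq2m$.
\end{proof}

The Hodge-theoretic symmetry of the normal-crossing case (cf. \cite{harder}) also carries over.
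\begin{cor}
If $X$ is projective and $\Pi$ is nodal, then for $0\leq j\leq n$ and all $i$, cup product with
$[\Phi]^j$ is an isomorphism
\[\mathrm{gr}_F^{n-j}H^i(U,\C)\to\mathrm{gr}_F^{n+j}H^{i+2j}(U,\C).\]
\end{cor}
\begin{proof}
Let $\tilde\Omega^p$ be the sheaf of orbifold log $p$-forms on a log-symplectic resolution.
By \cite{steenbrink-v}, \S1, we have
$\mathrm{gr}_F^pH^{p+q}(U,\C)=H^q(\tilde X,\tilde\Omega^p)$. Wedge product with $\Phi^j$ is an
isomorphism $\tilde\Omega^{n-j}\to\tilde\Omega^{n+j}$, as one sees in each chart.
\end{proof}

\subsection{Examples}
\begin{example}\label{elliptic}
On $\C^4$ with coordinates $x,y,z,t$ let
\[F=x^4+y^4+z^2,\qquad v=x\del_x+y\del_y+2z\del_z,\]
\[\Pi=\del_t\wedge v+F_x\,\del_y\wedge\del_z+F_y\,\del_z\wedge\del_x+F_z\,\del_x\wedge\del_y.\]
This is one of Pym's elliptic singularities \cite{pym}. Here $D=\ddiv(F)$ is singular only along
the $t$-axis. The blowup of the axis with weights $(1,1,2)$ is a log-symplectic resolution, with a
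line of orbifold points.

No log-symplectic resolution is smooth. Indeed, let $P$ be the exceptional divisor of the weighted
blowup. It meets the proper transform of $D$ transversely and away from the orbifold points. So the
exceptional divisors of discrepancy $-1$ for $(X,D)$ are $P$ and the monomial valuations along this
intersection, and $F$ has order $\geq4$ on each. The exceptional set of a smooth log-symplectic
resolution would be a union of such divisors and would contain the preimage of the axis. Lifting a
general line through the origin, we would find that $F$ has order $\geq4$ on this line. But that
order is 2.

If we take instead $F=x^4+y^4+z^4$ and let $v$ be the ordinary Euler field in $x,y,z$, the same
formula gives a bivector which is not Poisson. Its Pfaffian divisor is smooth outside codimension 3
but is not lc. So the Jacobi identity is essential in Theorem \ref{mainthm}.
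\end{example}

\begin{example}
Let $\Sigma$ be a compact Poisson surface whose degeneracy curve $C$ is reduced and nodal. The Hilbert
scheme $\Sigma^{[n]}$ has an induced Poisson structure \cite{bottacin}, whose Pfaffian is the norm of the
equation of $C$. The schemes having a punctual component of length $m$ at some smooth point of $C$
form a set of codimension $m$. At a node the codimension is $m+1$. So outside codimension 3 the
structure is locally a product of a symplectic factor with one of three models: $\Sigma$ at a point of
$C$; $\Sigma\times \Sigma$ at two smooth points of $C$; or $\Sigma^{[2]}$ at a double point transverse
to a smooth branch $y=0$ of $C$. In the last case, in the chart of ideals
$(y^2-sy+p,\ x-ay-b)$, the Pfaffian is $p$. Hence the structure is nodal, and $\Sigma^{[n]}$ has a
log-symplectic resolution. For smooth $C$ an explicit resolution is given in \cite{ran-hilb}.
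\end{example}

\begin{example}
The degeneracy divisor of the Feigin-Odesskii structure $q_{2n+1,1}$ on $\P^{2n}$ is the secant
hypersurface of an elliptic normal curve. It is reduced and singular only in codimension 3 (see
\cite{gualtieri-pym}, \S8). So Theorem \ref{mainthm} applies for all $n$.
\end{example}

\subsection{Toric Poisson structures}
Call $x\in X$ a \emph{corner} if $D=\ddiv(x_1\cdots x_{2n})$ in some local coordinates centered at $x$.
Near a corner,
\[\Phi=\sum_{i<j}b_{ij}\,\eta_i\wedge\eta_j,\qquad \eta_i=dx_i/x_i.\]
The corner is \emph{very general} if the numbers $b_{ij}(x)$, $i<j$, are linearly independent over $\Q$.

\begin{thm}\label{toric}
Let $(X,\Pi)$ be a generically symplectic compact K\"ahlerian Poisson manifold of dimension $2n\geq4$
which has a very general corner. Then $X$ is a toric variety, $\Pi$ is invariant under the torus, and
$D$ is the toric boundary.
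\end{thm}
\begin{proof}
Let $x$ be the corner and $g:Y\to X$ a log resolution. A section $\psi$ of $\Omega^2_Y\llog{E}$ is closed,
and is a log form on $X$ wherever $D_\red$ has normal crossings. We claim first that every skew-symmetric
matrix occurs as the matrix $(\psi_{ij}(x))$ of such a section in the basis $(\eta_i)$.

Choose real numbers $\lambda_i>0$, linearly independent over $\Q$, and consider for small $t>0$ the torus
\[T_t=\{|x_i|=t^{\lambda_i},\ i=1,\dots,2n\}\subset U.\]
Integration over its coordinate 2-tori gives a map $\rho:H^2(U,\C)\to\C^{\binom{2n}{2}}$, defined over
$\Q$ and independent of $t$. Letting $t\to0$ we get $\rho[\psi]=(2\pi\sqrt{-1})^2(\psi_{ij}(x))$, and
likewise for $\Phi$. By hypothesis $\rho[\Phi]$ lies in no rational hyperplane. So $\rho$ is onto.

As $t\to0$, each nonzero holomorphic germ at $x$ has a single dominant monomial on $T_t$. Since $g$ is
projective, it follows that $g\inv(T_t)$ shrinks to a point of $Y$. So $\rho$ kills the classes which vanish
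locally on $Y$. By \cite{deligne}, these classes form $W_3H^2(U,\C)$, and
\[H^2(U,\C)=W_3+H^0(Y,\Omega^2_Y\llog{E}).\]
This proves the claim.

Now let $\E=T_X\mlog{D_\red}$. This is a reflexive sheaf, free near $x$. Each $\psi$ gives a map
$\E\to\E^*$, and by \S\ref{log-sec}, $\Pi$ gives a map $\E^*\to\E$. Let $A$ be the matrix of $\Pi$ at
$x$, which is invertible. The image of the evaluation map
\[\End(\E)\to M_{2n}(\C)\]
at $x$ contains $AC$ for every skew-symmetric $C$. For a vector $v\neq0$, the vectors $Cv$ fill out the
hyperplane $v^\perp$. So a nonzero subspace invariant under all the $AC$ contains $A(v^\perp)$ for each
of its nonzero elements $v$. It thus has dimension $\geq2n-1\geq2$, hence contains two distinct
hyperplanes, and is the whole space. By Burnside's theorem the evaluation map is onto.

The algebra $\End(\E)$ is finite-dimensional, so by Wedderburn's theorem the matrix units of
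$M_{2n}(\C)$ lift to it. The sum of the diagonal ones is an idempotent of full rank at $x$, hence is the
identity. Therefore
\[\E\simeq L^{\oplus2n},\]
where $L$ is reflexive of rank 1, i.e. a line bundle. There are nonzero maps in both directions between
$\E$ and $\E^*$, so $L^2$ is trivial.

Suppose first that $L$ is trivial. Then $\g=H^0(\E)$ consists of vector fields vanishing at $x$, and taking
linear parts identifies $\g$ with the diagonal matrices. In particular $\g$ is abelian. By Poincar\'e's
theorem, the element whose linear part is the identity is the Euler field in suitable coordinates. The
other elements commute with it, so they are linear. Thus $\g$ has a basis $v_i$ with $v_i=x_i\del/\del x_i$
in these coordinates. The automorphisms $\exp(2\pi\sqrt{-1}\,v_i)$ are the identity near $x$, hence
everywhere. So $(\C^*)^{2n}$ acts faithfully on the compact manifold $X$, with a fixed point. A compact
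connected complex manifold with such an action of a torus of its own dimension is a toric variety
(\cite{ishida-karshon}, Thm. 1). Finally $\Pi$ is a section of $\wedge^2\E=\wedge^2\g\otimes\O_X$. So
$\Pi=\sum a_{ij}v_i\wedge v_j$ with constant coefficients, and $D$ is the toric boundary.

If $L$ were nontrivial, the preceding paragraph would apply to the connected \'etale double cover $X'$
defined by $L$. Then $1=\chi(\O_{X'})=2\chi(\O_X)$, which is impossible.
\end{proof}

\begin{rem}
Theorem \ref{toric} fails in dimension 2, where every corner is very general, as a nodal cubic in $\P^2$
shows. Products of such surfaces show that some condition on the $b_{ij}(x)$ is needed in every dimension.
\end{rem}

\end{document}
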